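% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1
\NoRunningHeads
\define\bC{\bold C}
\define\bZ{\bold Z}
\define\bB{\bold B}

\topmatter
\title Topological triviality, Whitney's condition $(a)$, and the Milnor number of complete intersections\endtitle
\endtopmatter
\document

A family of singularities may be called equisingular because its members have the same topology, or because the limits of tangent spaces to its total space behave well along the parameter space. The isotopy theorems of Thom and Mather lead from conditions of the second kind to conditions of the first. This paper concerns the opposite direction, for the weaker of Whitney's two conditions.

Brian\c con and Speder \cite{B-S} showed that a topologically trivial family need not satisfy condition $(b)$. For hypersurfaces with isolated singularities, topological triviality makes the Milnor number constant, and a theorem of L\^e and Saito \cite{L-S} then gives condition $(a)$. Thom asked whether every topologically trivial family of complex analytic sets is $(a)$-regular along its parameter space. The question is recorded as open by Gaffney, Trotman and Wilson \cite{G-T-W, \S1}. We show that {\it the answer is no for normal isolated singularities of every dimension at least three, and yes for isolated complete intersection singularities (ICIS) of every dimension and codimension}.

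For ICIS, the earlier criteria for $(a)$ use more than the Milnor number. Gaffney and Kleiman assume that all the associated multiplicities of the Jacobian module are constant \cite{G-K, 4.2}, or that a whole chain of Milnor numbers is constant \cite{G-K, 5.2}. The theorem of Gaffney and Massey on Thom's condition $A_f$ (\cite{G-M, 5.8}, \cite{Kl, 2.2}) assumes that the Milnor numbers of the fibres and of a family of hypersurface sections are both constant. In the criteria for $A_f$ on arbitrary spaces of \cite{B-M-M, 4.2.1} and \cite{M2}, condition $(a)$ is among the hypotheses.

In Section 1, we fix definitions and record what topological triviality gives in general: the fibre is a non-characteristic transversal. Hence $(a)$ does hold if the family is trivial for every linear retraction onto the parameter space.

In Section 2, we construct the counterexamples (Theorem 2.2). The simplest is the family of threefolds
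$$
\{z_1^2+z_2^3+w^2v_1v_2=tw\}/\!/\bC^*,
$$
where $z_1,z_2,w,v_1,v_2$ have weights $3,2,6,-1,-5$. It is ambiently topologically trivial. It fails $(a)$, and it also fails every one of the weaker $(t^r)$ conditions studied in \cite{G-T-W}.

In Section 3, we prove a purity theorem (3.4): in a family of singular ICIS, the Milnor number cannot jump only in codimension two. The proof applies Hartogs' theorem to periods.

In Section 4, we deduce that constancy of the Milnor number alone implies $(a)$ for ICIS (Theorem 4.1), and we draw consequences for sections by transversals.

\head \S 1. Background on limiting tangent hyperplanes and topological triviality\endhead

By a {\it family} we mean the germ at $0$ of a reduced equidimensional complex analytic set $X\subset\bC^n\times\bC^k$ which contains $Y=\{0\}\times\bC^k$ as a nowhere dense subset. The coordinates are $(x,y)$, and $X_y\subset\bC^n$ is the fibre over $y$. If $k=1$ we write $t$ for $y$.

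\definition{Definition 1.1} The family is {\it topologically trivial} if there is a germ of homeomorphism $X\to X_0\times\bC^k$ which preserves $y$ and is the identity on $Y$. It is topologically trivial {\it for the linear retraction} $y-Ax$ if its image under $(x,y)\mapsto(x,y-Ax)$ is topologically trivial.
\enddefinition

\definition{Definition 1.2} A linear form $\xi$ on $\bC^{n+k}$ is a {\it limiting covector} if $\xi=\lim\xi_i$, where $\xi_i$ vanishes on the tangent space to $X$ at a smooth point $q_i\notin Y$, and $q_i\to0$. Condition $(a)$ holds at $0$ if every limiting covector vanishes on $Y$.

A {\it direct transversal} is a submanifold $P$ through $0$ with $T_0P\oplus Y=\bC^{n+k}$. It is {\it non-characteristic} if no non-zero limiting covector vanishes on $T_0P$. For $r\ge1$, condition $(t^r)$ holds if every $C^r$ direct transversal is transverse to the smooth part of $X-Y$ near $0$.
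\enddefinition

Condition $(a)$ implies $(t^r)$ for all $r\ge1$.

\proclaim{Lemma 1.3} Condition $(a)$ holds iff every complex linear direct transversal is non-characteristic.
\endproclaim
\demo{Proof} A non-zero linear form is non-zero on $Y$ iff its kernel contains a complement of $Y$.\qed\enddemo

\proclaim{Proposition 1.4} If $X$ is topologically trivial, then $\bC^n\times\{0\}$ is non-characteristic. If $X$ is topologically trivial for every linear retraction, then $(a)$ holds.
\endproclaim
\demo{Proof} We use a theorem of Massey \cite{M1, Theorem 3.4}. Let $s$ be a holomorphic function with $s(0)=0$, and suppose that the vanishing cycles of a constructible complex along $s$ are zero near $0$. Then $ds(0)$ is not a limit of covectors conormal to a stratum whose normal Morse data for that complex are non-zero.

Let $s$ be a non-zero linear form in $y$. The trivialization identifies $X$ with a product $X'\times\bC$, and $s$ with the second projection. The intersection cohomology complex is a topological invariant \cite{Go-Ma}, so up to a shift it is pulled back from $X'$. Hence its vanishing cycles along $s$ are zero. Its Morse data along the open strata are non-zero, so $s$ is not a limiting covector. This proves the first statement, and the second follows by Lemma 1.3.\qed\enddemo

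Suppose $k=1$ and $X$ is defined by $F$. In the language of \cite{G-T-W, 1.5 and 1.10}, Proposition 1.4 says that topological triviality makes $\partial F/\partial t$ integrally dependent on the module generated by the $\partial F/\partial x_i$. Thom's question is whether the dependence must be strict.

The question has content only when $Y$ is tied to the singularities of the fibres, as the next example shows.

\example{Example 1.5} The hypersurface $V=\{z_1^2+z_2^2+z_3^2+z_4^3=0\}$ is a topological manifold \cite{Br}, and it contains the line $\gamma(t)=(t,it,0,0)$. So the translates $V-\gamma(t)$ form a topologically trivial family. The tangent hyperplane to $V$ along $\bC^*(1,-i,0,0)$ does not contain $\gamma'(0)$, so $(a)$ fails. But here $Y$ runs through smooth points, and the singular point leaves $Y$.
\endexample

In the counterexamples which follow, each fibre is singular at $0$ and nowhere else.

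\head \S 2. Topologically trivial families which are not $(a)$-regular\endhead

Fix $\ell\ge2$ and distinct primes $e_1,\dots,e_\ell$. Put
$$
m=e_1\cdots e_\ell,\qquad g(z)=z_1^{e_1}+\dots+z_\ell^{e_\ell}.
$$
Let $\bC^*$ act on $\bC^{\ell+3}$, with coordinates $z_1,\dots,z_\ell,w,v_1,v_2$, by the weights
$$
m/e_1,\ \dots,\ m/e_\ell,\ m,\ -1,\ 1-m.
$$
The monomial $u=wv_1v_2$ is invariant. Let $Z\subset\bC^{\ell+3}\times\bC$ be the invariant hypersurface
$$
g(z)=(t-u)w.\tag 2.1
$$
Choose non-constant monomials $\pi_1=u,\pi_2,\dots,\pi_n$ which generate the ring of invariants of $\bC^{\ell+3}$. Let $X\subset\bC^n\times\bC$ be the image of $Z$ under $\pi\times\text{id}$.

Since $\bC^*$ is reductive, $X$ is closed and equals $Z/\!/\bC^*$, and the scheme-theoretic fibre $X_t$ is $Z_t/\!/\bC^*$. The fibre of $\pi$ over $0$ is
$$
N=\{z=0,\ w=0\}\cup\{v_1=v_2=0\}.
$$
Outside $N$ the orbits are closed. They are also free, because each negative weight is prime to each positive weight. So $X_t-\{0\}$ is the orbit space of $Z_t-N$. Clearly $X$ contains $Y=\{0\}\times\bC$.

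\proclaim{Theorem 2.2} The variety $X$ is flat over the $t$-line and has the following properties.
\roster
\item Each $X_t$ is a normal variety of dimension $\ell+1$. It is singular at $0$ and smooth elsewhere.
\item There is a homeomorphism $X\to X_0\times\bC$ which preserves $t$ and is the identity on $Y$. If $\bC^n$ is embedded in $\bC^{2n}$ as $\bC^n\times\{0\}$, it extends to a homeomorphism of $\bC^{2n}\times\bC$ which preserves $t$.
\item The hyperplane $\{t=x_1\}$, which is a direct transversal, is tangent to $X-Y$ at points arbitrarily close to $0$. Hence $(a)$ fails at $0$, and so does $(t^r)$ for every $r\ge1$.
\endroster
\endproclaim

The construction was suggested by Wahl's smoothings of Milnor number zero \cite{W}. Those come from quotients of $v_1v_2=z^m+t$, and their Milnor fibres have torsion in homology. Replacing $z^m$ by a polynomial whose link is a homology sphere removes the torsion. Corr\^ea, Koll\'ar, Schreieder and Wang \cite{C-K-S-W} use monodromy of the same kind to make singularities invisible to homology. When $g=z_1^2+z_2^3$ and $t=1$, equation (2.1) is that of the Russell cubic \cite{K-R}, with $v_1v_2$ as one of the variables.

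We need three lemmas. Their aim is to apply the $h$-cobordism theorem, as L\^e and Ramanujam did for hypersurfaces \cite{L-R}.

\proclaim{Lemma 2.3} The variety $X$ is flat over $\bC$, and $t$ is a submersion on $X-Y$. For every $t$, the fibre $X_t$ is irreducible and normal of dimension $\ell+1$, and $X_t-\{0\}$ is smooth and simply connected.
\endproclaim
\demo{Proof} The hypersurface $Z$ is irreducible, so $X$ is too, and flatness follows. At a singular point of $Z_t$ we have $z=0$ and $w^2v_1=w^2v_2=0$. Such points lie in $N$, and they form a set of dimension at most $2$, whereas $\dim Z_t\ge4$. So $Z_t$ is normal and irreducible, and $t$ is a submersion on $Z-(N\times\bC)$. These properties pass to the quotient.

An orbit on which $v_1\ne0$ has exactly one point with $v_1=1$. Hence $X_t-\{0\}$ contains the Zariski open set
$$
O=\{(z,w,v_2): g(z)+w^2v_2=tw,\ (z,w)\ne0\}.
$$
The functions $(z,w)$ identify $O\cap\{w\ne0\}$ with $\bC^\ell\times\bC^*$. So the fundamental group of $X_t-\{0\}$ is generated by any loop in $O\cap\{w\ne0\}$ on which $w$ has winding number one.

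Since $\ell\ge2$, there is a point of $O$ with $w=0$, $g(z)=0$ and $z\ne0$. There $dg\ne0$, so $w$ is part of a coordinate system on $O$. A small circle in the coordinate $w$ is a loop of the required kind, and it bounds a disc in $O$.\qed\enddemo

\proclaim{Lemma 2.4} The variety $X_1$ is contractible. Its link at $0$ is simply connected, with second homotopy group $\bZ$.
\endproclaim
\demo{Proof} Cover $X_1$ by the open sets
$$
U=\{u\notin[1,\infty)\},\qquad V=\{\operatorname{Re}u>0\}.
$$

Over $U$ put $z_i'=z_i(1-u)^{-1/e_i}$, using the principal branch. Then (2.1) becomes $w=g(z')$. So $U$ is identified with the open subset $\{g(z')v_1v_2\notin[1,\infty)\}$ of the quotient $T=\bC^{\ell+2}/\!/\bC^*$, where $\bC^{\ell+2}$ has coordinates $(z',v)$. The maps $v\mapsto\lambda v$, $0\le\lambda\le1$, preserve this subset and contract it to $0$. They also exhibit $T$ as a cone, so the link of $X_1$ at $0$ is homotopy equivalent to
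$$
T-\{0\}=\bigl((\bC^\ell-\{0\})\times(\bC^2-\{0\})\bigr)/\bC^*.
$$
This is the base of a principal $\bC^*$-bundle whose total space is $2$-connected. The statement about the link follows.

On $V$ the variables $w,v_1,v_2$ are non-zero. Setting $v_1=1$ and $v_2=u/w$ gives
$$
V=\{(z,w,u): g(z)=(1-u)w,\ w\ne0,\ \operatorname{Re}u>0\}.
$$
The maps $(z_i,w,u)\mapsto(\lambda^{1/e_i}z_i,\,w,\,1-\lambda(1-u))$ retract $V$ onto $\{z=0,\ u=1\}$. So $w:V\to\bC^*$ is a homotopy equivalence.

On $U\cap V$ we have $w=g(z)/(1-u)$. Thus $(z,u)$ identifies $U\cap V$ with the product of $\bC^\ell-g^{-1}(0)$ and a slit half plane. Up to homotopy, the inclusion $U\cap V\to V$ is therefore the Milnor fibration
$$
g:\bC^\ell-g^{-1}(0)\to\bC^*.
$$
Its fibre is a bouquet of $(\ell-1)$-spheres. The eigenvalues of its monodromy $h$ are the products $\zeta_1\cdots\zeta_\ell$, where $\zeta_i^{e_i}=1$ and $\zeta_i\ne1$ \cite{Mi1, Theorem 9.1}. These are the primitive $m$-th roots of unity, each occurring once. Since $m$ is not a prime power, the $m$-th cyclotomic polynomial takes the value $1$ at $1$. So $1-h$ is invertible over $\bZ$.

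By the Wang sequence, $g$ induces an isomorphism on integral homology. It is onto on fundamental groups, since its fibre is connected. As $U$ is contractible, the Mayer--Vietoris sequence and van Kampen's theorem show that $X_1$ is acyclic and simply connected.\qed\enddemo

We now use a second action of $\bC^*$, given by
$$
\lambda*(z_i,w,v,t)=(\lambda^{2m/e_i}z_i,\ w,\ \lambda^mv,\ \lambda^{2m}t).
$$
It preserves $Z$ and descends to $X$. Every $\pi_j$ involves $v_1$ or $v_2$, so the coordinate $x_j$ has a positive weight $c_j$. In particular the germs $(X_t,0)$, and the varieties $X_t$, are all isomorphic for $t\ne0$. Put
$$
c=c_1\cdots c_n,\qquad\rho(x)=\sum|x_j|^{2c/c_j},
$$
so that $\rho(\lambda*x)=|\lambda|^{2c}\rho(x)$.

The function $\rho$ has no critical points on $X_0-\{0\}$. So there is an $\eta>0$ such that $X_t$ is transverse to $\{\rho=1\}$ for $|t|\le\eta$. Let $L_t=X_t\cap\{\rho=1\}$ and $L=L_0$. Ehresmann's theorem gives a continuous family of diffeomorphisms $\varepsilon_t:L\to L_t$ for $|t|\le\eta$. The action of the positive reals identifies $X_0\cap\{\rho\le1\}$ with the cone $CL$ over $L$. Thus $L$ is homotopy equivalent to $X_0-\{0\}$, and it is simply connected.

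\proclaim{Lemma 2.5} Let $K=X_\eta\cap\{\rho\le1\}$. There is a homeomorphism $\kappa:CL\to K$ which takes the vertex to $0$ and the base to $L_\eta$.
\endproclaim
\demo{Proof} By homogeneity, $\rho$ has no critical points on $X_\eta\cap\{\rho\ge1\}$. So $K$ is a deformation retract of $X_\eta$, and $K-\{0\}$ is a deformation retract of $X_\eta-\{0\}$.

For small $\delta$, the set $K'=X_\eta\cap\{\rho\le\delta\}$ is a cone with vertex $0$ over the link $L'=X_\eta\cap\{\rho=\delta\}$. Consider the cobordism $W=X_\eta\cap\{\delta\le\rho\le1\}$ between $L'$ and $L_\eta$. It is homotopy equivalent to $K-\{0\}$. By Lemmas 2.3 and 2.4, the manifolds $W$, $L'$ and $L_\eta$ are simply connected, and
$$
H_*(W,L';\bZ)=H_*(K,K';\bZ)=0.
$$
The real dimension of $W$ is $2\ell+2\ge6$. By the $h$-cobordism theorem \cite{Mi2, Theorem 9.1}, $W$ is diffeomorphic to $L'\times[0,1]$. So $K$ is a cone over $L_\eta\cong L$.\qed\enddemo

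\demo{Proof of the Theorem} We begin with (2). Let $\Sigma\subset X$ and $\Sigma'\subset X_0\times\bC$ be the compact sets on which $\max(\rho,|t|/\eta)=1$. Every orbit of the positive reals other than the origin meets $\Sigma$, respectively $\Sigma'$, exactly once. So it suffices to construct a homeomorphism $\Sigma'\to\Sigma$ which preserves $t$ and fixes the points of $Y$. Its equivariant extension is then a homeomorphism $X_0\times\bC\to X$ with the same properties.

We have
$$
\Sigma'=(L\times\{|t|\le\eta\})\cup(CL\times\{|t|=\eta\}).
$$
On the first piece we use the maps $\varepsilon_t$. For the second, let $t(\theta)=\eta e^{i\theta}$, $0\le\theta\le2\pi$, and consider the homeomorphisms
$$
\kappa_\theta=e^{i\theta/2m}*\kappa:CL\to X_{t(\theta)}\cap\{\rho\le1\}.
$$
After composing $\kappa_\theta$ with the cone on $(\kappa_\theta|_L)^{-1}\varepsilon_{t(\theta)}$, we may assume that $\kappa_\theta|_L=\varepsilon_{t(\theta)}$. Then $\psi=\kappa_{2\pi}^{-1}\kappa_0$ is a homeomorphism of $CL$ which fixes the vertex and every point of $L$.

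Let $\psi_\theta$ be a rescaled copy of $\psi$ on the subcone of height $\theta/2\pi$, and the identity outside it. This is Alexander's isotopy from the identity to $\psi$. The maps $\kappa_\theta\psi_\theta$ agree for $\theta=0$ and $\theta=2\pi$, restrict to $\varepsilon_{t(\theta)}$ on $L$, and take the vertex to $0$. They complete the homeomorphism $\Sigma'\to\Sigma$.

For the ambient statement we use Klee's trick. Write the trivialization as $h_t:X_t\to X_0$. By Tietze's theorem, $h_t(x)$ and $h_t^{-1}(x)$ extend to continuous maps $H$ and $H'$ from $\bC^n\times\bC$ to $\bC^n$. The map
$$
(x,x',t)\mapsto\bigl(x'+H(x,t),\ x-H'(x'+H(x,t),t),\ t\bigr)
$$
is a homeomorphism of $\bC^{2n}\times\bC$. It takes $(x,0,t)$ to $(h_t(x),0,t)$ when $x\in X_t$. This proves (2).

By Lemma 2.4, the link of $X_1$ at $0$ is not a homotopy sphere. So by (2) every $X_t$ is singular at $0$. The rest of (1) is in Lemma 2.3.

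For (3), work in the open subset of $X-Y$ where $v_1=1$ and $w\ne0$. It has coordinates $(z,w,v_2)$, and by (2.1)
$$
t-x_1=t-u=g(z)/w.
$$
This function and its differential vanish wherever $z=0$. In particular they vanish at the point $q_w$ given by $z=0$ and $v_2=0$. At $q_w$ we have $t=0$. As $w\to0$, the point $q_w$ tends to $(\pi(0,0,1,0),0)$, which is the origin. So $\{t=x_1\}$ is tangent to $X-Y$ at every $q_w$, and $dt-dx_1$ is a limiting covector which does not vanish on $Y$.\qed\enddemo

\remark{Remark 2.6} The retraction $s=t-\lambda x_1$ presents $X$ as the quotient of $g(z)+(1-\lambda)w^2v_1v_2=sw$. For $\lambda\ne1$ this is the original family with $v_2$ rescaled. For $\lambda=1$ the special fibre has a non-isolated singularity. So topological triviality depends on the retraction, even when the fibres have isolated singularities.

Equivalently, the quotients of $g(z)+b_1w^2v_1v_2=b_2w$ have the same topological type at $0$ for all $(b_1,b_2)\ne(0,0)$, and they degenerate at the single point $(0,0)$. The next section shows that the Milnor number of a complete intersection cannot behave in this way.
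\endremark

\head \S 3. Periods and the purity of the Milnor number\endhead

Let $(X_0,0)\subset\bC^n$ be an ICIS of dimension $d\ge1$, defined by $p=n-d$ equations. We allow smooth germs, for which $\mu=0$. Let $G(x,\beta)$ be a deformation of the equations, with $\beta$ in a ball $B$.

We always work with a good representative. Thus $\bB$ is a closed Milnor ball for $X_0$, and $B$ is so small that each $X_\beta=\{x\in\bB:G(x,\beta)=0\}$ is smooth along $\partial\bB$, is transverse to $\partial\bB$, and has finitely many singular points. Let $D\subset B$ be the set of $\beta$ for which $X_\beta$ is singular. Over $B-D$ the $X_\beta$ form a fibre bundle, whose fibre has the homotopy type of a bouquet of $\mu(X_0,0)$ spheres of dimension $d$.

We recall three standard facts, for which see \cite{Lo, Chapters 2 and 4--8}.

\medskip
\noindent(3.1) For every $b\in B$,
$$
\sum_{x\in X_b}\mu(X_b,x)\le\mu(X_0,0),\qquad
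\chi(X_b)=1+(-1)^d\Bigl(\mu(X_0,0)-\sum_{x\in X_b}\mu(X_b,x)\Bigr).
$$
If $0\in X_b$, if $\bB'$ is a Milnor ball for $(X_b,0)$, and if $\beta\notin D$ is close to $b$, then $H_d(X_\beta\cap\bB')\to H_d(X_\beta)$ is injective.

\medskip
\noindent(3.2) Suppose that $X_0$ is singular, $G$ is versal, and $B$ is sufficiently small. Then $G$ is also versal at every nearby point, and $D$ is an irreducible hypersurface. For $\beta$ in $D$ outside a proper analytic subset, $X_\beta$ has exactly one singular point, and near it the family has the form $\sum_{i=0}^d\zeta_i^2=\tau$, with $\tau$ a coordinate on $B$. We call these the {\it general} points of $D$. The vanishing cycles at general points, transported to a base point $\beta_0\in B-D$, generate $H_d(X_{\beta_0})$. Up to sign they form a single orbit of the monodromy group.

\medskip
\noindent(3.3) In the situation of (3.2), let $\omega$ be a polynomial $d$-form on $\bC^n$, and let $\gamma(\beta)\in H_d(X_\beta)$ vary continuously. Then $\int_{\gamma(\beta)}\omega$ is a multivalued holomorphic function on $B-D$. It is bounded near a general point of $D$, in any sector on which $\arg\tau$ is bounded. The classes of polynomial $d$-forms span $H^d(X_\beta;\bC)$.

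\medskip
The boundedness in (3.3) holds because $\gamma(\beta)$ is represented by cycles of bounded volume. Indeed the family is a product away from the double point, and near it one needs only the vanishing sphere and a disc dual to it. The last assertion follows from the holomorphic de Rham theorem on the Stein manifold $\operatorname{int}X_\beta$, together with polynomial approximation on the ball.

\proclaim{Theorem 3.4} (Purity Theorem) Let $F(x,b)$, $b\in(\bC^2,0)$, define a family of ICIS $(X_b,0)$ of dimension $d\ge1$. Suppose that $\mu(X_b,0)=\mu\ge1$ for all small $b\ne0$. Then $\mu(X_0,0)=\mu$.
\endproclaim

The cycles which vanish at the origin of $X_b$, for $b\ne0$, span a sublattice of the Milnor lattice of $X_0$. We will show that it is invariant under the whole monodromy group. The argument is in the spirit of Grothendieck's local Lefschetz theorems \cite{Gr}.

\demo{Proof} Enlarge $F$ to a versal deformation
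$$
G(x,b,a)=F(x,b)+\sum a_iE_i(x)
$$
of $X_0$, which is singular by (3.1). Write $\beta=(b,a)$, and identify $b$ with $(b,0)$. Fix a small $R>0$, and let $S=\{(b,0):0<|b|<2R\}\subset B$.

\smallskip
{\it Step 1: the sublattice.} For $b\in S$, choose a Milnor ball $\bB_b\subset\bB$ for $(X_b,0)$. Choose an open ball $U_b\subset B$ about $b$ over which the $X_\beta\cap\bB_b$ form a good representative. For $\beta\in U_b-D$, let $\Lambda^b_\beta$ be the smallest primitive sublattice of $H_d(X_\beta;\bZ)$ which contains the image of $H_d(X_\beta\cap\bB_b;\bZ)$. By (3.1) these lattices form a local system of rank $\mu$ on $U_b-D$. Its germ at $b$ does not depend on the choice of $\bB_b$.

Let $b'\in S\cap U_b$. Using a Milnor ball for $(X_{b'},0)$ contained in $\bB_b$, we see that $\Lambda^{b'}\subset\Lambda^b$ near $b'$. Both are primitive of rank $\mu$. Hence $\Lambda^{b'}=\Lambda^b$ near $b'$.

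\smallskip
{\it Step 2: period determinants.} Fix polynomial $d$-forms $\omega_1,\dots,\omega_\mu$ and $\omega_1',\dots,\omega_\mu'$. For $\beta\in U_b-D$, choose a basis $\gamma_1,\dots,\gamma_\mu$ of $\Lambda^b_\beta$ and put
$$
f_b(\beta)=\det\Bigl(\int_{\gamma_i}\omega_j\Bigr)\,\det\Bigl(\int_{\gamma_i}\omega_j'\Bigr).
$$
A change of basis has determinant $\pm1$, so $f_b$ is a single-valued holomorphic function. By (3.3) it is bounded near the general points of $D$. The other points of $D$ have codimension at least two. By Riemann's extension theorems, $f_b$ is holomorphic on $U_b$. By Step 1, $f_b$ and $f_{b'}$ have the same germ at $b'$ whenever $b'\in S\cap U_b$.

\smallskip
{\it Step 3: extension to the origin.} Expand the functions $f_b$ in powers of $a$. Their coefficients glue to holomorphic functions $f_\alpha$ on $S$. By Hartogs' theorem, each $f_\alpha$ extends to the ball $|b|<2R$ in $\bC^2$.

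Let $\Delta$ be the closed polydisc of radius $\eta$ in the variables $a$. If $\eta$ is small, the sphere $|b|=R$ is covered by finitely many compact sets $K_j$ such that each $K_j\times\Delta$ lies in one of the $U_b$. This $\eta$ does not depend on the forms. Cauchy's estimates give $|f_\alpha|\le C\eta^{-|\alpha|}$ on the sphere, and the maximum principle gives the same bound inside it. Hence
$$
f=\sum f_\alpha(b)a^\alpha
$$
is holomorphic on $\Omega=\{|b|<R\}\times\operatorname{int}\Delta$. It has the same germ as $f_b$ at each $b\in S\cap\Omega$.

\smallskip
{\it Step 4: invariance.} Let $B'\subset\Omega$ be a ball about $0$ to which (3.2) applies. Choose $b\in S\cap B'$, a ball $U'\subset U_b\cap B'$ about $b$, and a point $\beta_0\in U'-D$. Then $f=f_b$ on $U'$, for every choice of the forms. Write $\Lambda=\Lambda^b_{\beta_0}$, and let $\nu=\gamma_1\wedge\dots\wedge\gamma_\mu$ for a basis of $\Lambda$.

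Let $T$ be the monodromy of a loop in $B'-D$ based at $\beta_0$. Analytic continuation of $f_b$ along this loop replaces each $\gamma_i$ by $T\gamma_i$. But $f$ is single-valued on $B'$. Therefore
$$
\langle T\nu,\omega\rangle\,\langle T\nu,\omega'\rangle=\langle\nu,\omega\rangle\,\langle\nu,\omega'\rangle,
$$
where $\omega$ and $\omega'$ are the exterior products of the classes of the $\omega_j$ and of the $\omega_j'$. By (3.3), such products span the $\mu$-th exterior power of $H^d(X_{\beta_0};\bC)$. So $T\nu\otimes T\nu=\nu\otimes\nu$. It follows that $T\nu=\pm\nu$, and $T\Lambda=\Lambda$.

\smallskip
{\it Step 5: conclusion.} The germ $(X_b,0)$ is singular, and $G$ is a versal deformation of it. So the set of $\beta\in U'$ for which $X_\beta\cap\bB_b$ is singular is a non-empty hypersurface contained in $D$. It therefore contains a general point of $D$. The vanishing cycle at that point lies in $\bB_b$. Transporting it within $U'-D$, we find that $\Lambda$ contains a vanishing cycle.

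By Step 4 and (3.2), $\Lambda$ contains all the vanishing cycles, and so $\Lambda=H_d(X_{\beta_0};\bZ)$. Comparing ranks gives $\mu=\mu(X_0,0)$.\qed\enddemo

\proclaim{Corollary 3.5} Let $(X_b,0)$ be a family of ICIS of positive dimension parametrised by a complex manifold. If $\mu(X_b,0)=\mu\ge1$ outside an analytic subset of codimension at least two, then $\mu(X_b,0)=\mu$ everywhere.
\endproclaim
\demo{Proof} Through each point of the subset there is a smooth surface germ which meets the subset only at that point. Apply the Theorem to it.\qed\enddemo

The hypothesis $\mu\ge1$ is necessary, as the family $x_1^2+x_2^2+b_1x_1+b_2x_2=0$ shows.

\head \S 4. The Milnor number, condition $(a)$ and the $(t^r)$ conditions\endhead

In this section $X=F^{-1}(0)$, where $F:(\bC^n\times\bC^k,0)\to(\bC^p,0)$ vanishes on $Y$, and $F(x,0)$ defines an ICIS of dimension $d=n-p\ge1$.

\proclaim{Theorem 4.1} If $\mu(X_y,0)$ is independent of $y$ near $0$, then $X$ satisfies $(a)$ along $Y$ at $0$. Moreover, every holomorphic direct transversal meets $X$ in an ICIS with the same Milnor number as $X_0$.
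\endproclaim

We first relate the Milnor number to topological triviality. We will use the following standard facts \cite{G-W-P-L}. Whitney's conditions hold outside a nowhere dense analytic subset of the smaller stratum. They are preserved by transverse pull-back, and they imply topological triviality.

\proclaim{Lemma 4.2} Suppose that $X$ is topologically trivial, and that the fibres have no singular points off $Y$ near $0$. Then $\mu(X_y,0)$ is constant. For an arbitrary one-parameter family of ICIS, $\mu(X_t,0)$ is constant for small $t\ne0$.
\endproclaim
\demo{Proof} Let $h_y:X_y\to X_0$ be the trivialization, and let $\bB$ be a small Milnor ball for $X_0$. Choose smaller Milnor balls $\bB'$ and $\bB''$ such that, for all small $y$,
$$
h_y(X_y\cap\bB'')\subset X_0\cap\bB'\subset h_y(X_y\cap\bB).
$$
The middle set is contractible. For small $y$, the function $|x|^2$ has no critical points on $X_y$ between $\partial\bB''$ and $\partial\bB$. So the inclusion $X_y\cap\bB''\subset X_y\cap\bB$ is a homotopy equivalence which factors through a contractible space. Hence $\chi(X_y\cap\bB)=1$, and (3.1) gives the first statement.

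In a one-parameter family, the singular points of the fibres form an analytic set of dimension at most one. Near $(0,t)$, for small $t\ne0$, this set is contained in $Y$ and Whitney's conditions hold. So the first statement applies there.\qed\enddemo

Now assume that $\mu(X_y,0)=\mu$ for all small $y$. If $\mu=0$, then $X$ is smooth and Theorem 4.1 is clear. So assume $\mu\ge1$. By (3.1), the fibres have no singular points off $Y$. Thus $F$ is a submersion along $X-Y$.

For a holomorphic germ $\varphi:(\bC^n,0)\to(\bC^k,0)$ and a small $s\in\bC^k$, put
$$
X(\varphi,s)=\{x:F(x,s+\varphi(x))=0\}.
$$
This is the section of $X$ by the graph of $s+\varphi$. Let $\mu(\varphi,s)$ be its Milnor number at $x=0$, with the value $\infty$ if it is not an ICIS of dimension $d$. Let $Y_1\subset Y$ be a nowhere dense analytic subset outside which $(X-Y,Y)$ satisfies Whitney's conditions.

\proclaim{Lemma 4.3} We have $\mu(\varphi,s)\ge\mu$, with equality if $s\notin Y_1$.
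\endproclaim
\demo{Proof} Suppose $s\notin Y_1$. Along $\{0\}\times\bC$, the map $(x,c)\mapsto(x,s+c\varphi(x))$ is transverse to $Y$, even with $c$ held fixed. By condition $(a)$ at $(0,s)$, it is also transverse to $X-Y$ nearby, with $c$ held fixed.

Hence the $X(c\varphi,s)$, $c\in\bC$, form a Whitney regular family of ICIS, with no singular points near $x=0$ other than $x=0$. By Lemma 4.2, $\mu(\varphi,s)=\mu(0,s)=\mu$. The inequality for arbitrary $s$ follows from (3.1), since $Y-Y_1$ is dense.\qed\enddemo

\proclaim{Lemma 4.4} If $\mu(\varphi,0)=\mu$, then the graph of $\varphi$ is non-characteristic.
\endproclaim
\demo{Proof} Suppose that $\xi\ne0$ is a limiting covector which vanishes on the graph of $d\varphi(0)$. Choose $\xi_i\to\xi$ and $q_i=(x_i,y_i)\to0$ as in Definition 1.2. Choose $v\in\bC^k$ with $\xi(0,v)\ne0$. Define linear maps $A_i:\bC^n\to\bC^k$ by
$$
A_i(e)=-\frac{\xi_i\bigl(e,d\varphi(x_i)e\bigr)}{\xi_i(0,v)}\,v.
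$$
Then $A_i\to0$, and $\xi_i$ vanishes on the graph of $d\varphi(x_i)+A_i$.

Put $\varphi_i=\varphi+A_i$ and $s_i=y_i-\varphi_i(x_i)$, so that $s_i\to0$. The graph of $s_i+\varphi_i$ passes through $q_i$, and it is not transverse to $X$ there. So $X(\varphi_i,s_i)$ is singular at $x_i\ne0$.

Apply (3.1) to the deformation $X(\varphi+A,s)$ of $X(\varphi,0)$, with parameters $(A,s)$. For large $i$, using Lemma 4.3, we get
$$
\mu=\mu(\varphi,0)\ge\mu(\varphi_i,s_i)+1\ge\mu+1,
$$
a contradiction.\qed\enddemo

\proclaim{Lemma 4.5} If $\mu(\varphi,0)$ is finite, then it equals $\mu$.
\endproclaim
\demo{Proof} The set of $c\in\bC$ with $\mu(c\varphi,0)=\infty$ is analytic, by the semicontinuity of fibre dimension applied to the singular loci of the $X(c\varphi,0)$. It does not contain $0$, so it is discrete. Its complement is connected and contains $0$ and $1$.

By Lemma 4.2, $\mu(c\varphi,0)$ takes a single value $\mu'$ on this complement, apart from isolated points. By (3.1) at $c=0$ we have $\mu'\le\mu$, and by Lemma 4.3 we have $\mu'\ge\mu$. So $\mu(c\varphi,0)=\mu$ for $c$ near $1$, $c\ne1$.

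Choose $v\in\bC^k$ such that $\sigma v\notin Y_1$ for all small $\sigma\ne0$. Consider the two-parameter family $X(c\varphi,\sigma v)$, with $(c,\sigma)$ near $(1,0)$. Its Milnor number at $x=0$ is $\mu$ when $\sigma\ne0$, by Lemma 4.3. We have just seen that it is $\mu$ when $\sigma=0$ and $c\ne1$. By the Purity Theorem it is $\mu$ at $(1,0)$.\qed\enddemo

\demo{Proof of Theorem 4.1} Let $A:\bC^n\to\bC^k$ be linear, and let $Q$ range over the homogeneous quadratic maps $\bC^n\to\bC^k$. The map
$$
(x,Q)\mapsto(x,Ax+Q(x))
$$
is a submersion where $x\ne0$. By Sard's theorem, for almost every $Q$ the graph of $A+Q$ is transverse to $X-Y$. For such a $Q$, the number $\mu(A+Q,0)$ is finite. By Lemmas 4.5 and 4.4, the graph of $A+Q$ is non-characteristic, and hence so is the graph of $A$. Lemma 1.3 now gives $(a)$.

Finally, a holomorphic direct transversal is the graph of some $\varphi$. By $(a)$ it is transverse to $X-Y$ near $0$. So $\mu(\varphi,0)$ is finite, and it equals $\mu$ by Lemma 4.5.\qed\enddemo

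Lemma 4.2 and Theorem 4.1 together answer Thom's question for complete intersections.

\proclaim{Corollary 4.6} A topologically trivial family of ICIS, whose fibres have no singular points off $Y$, satisfies $(a)$ along $Y$.
\endproclaim

The Grassmann modification theorem \cite{G-T-W, 2.13} says that $(t^1)$ holds iff the sections of $X$ by the linear direct transversals through $0$ form a Verdier equisingular family. So we also obtain the following.

\proclaim{Corollary 4.7} Let $X$ be a family of ICIS with constant Milnor number. Then the Milnor number is constant for every holomorphic retraction onto $Y$, and $(t^r)$ holds for every $r\ge1$. The sections of $X$ by the linear direct transversals through $0$ form a Verdier equisingular family.
\endproclaim
\demo{Proof} For the first statement, apply Theorem 4.1 at each point of $Y$ near $0$ to the fibre of the retraction. The other statements follow from $(a)$ and the theorem just quoted.\qed\enddemo

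By Theorem 2.2 and Remark 2.6, the analogues of these conclusions fail for topologically trivial families of normal isolated singularities. Our results do not settle Thom's question for surfaces which are not complete intersections, or for ambiently trivial families of hypersurfaces with non-isolated singularities.

\Refs
\widestnumber\key{C-K-S-W}

\ref\key Br \by E. Brieskorn \paper Beispiele zur Differentialtopologie von Singularit\"aten \jour Invent. Math. \vol 2 \yr 1966 \pages 1--14\endref

\ref\key B-M-M \by J. Brian\c con, P. Maisonobe and M. Merle \paper Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom \jour Invent. Math. \vol 117 \yr 1994 \pages 531--550\endref

\ref\key B-S \by J. Brian\c con and J.-P. Speder \paper La trivialit\'e topologique n'implique pas les conditions de Whitney \jour C. R. Acad. Sci. Paris \vol 280 \yr 1975 \pages 365--367\endref

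\ref\key C-K-S-W \by M. Corr\^ea, J. Koll\'ar, S. Schreieder and B. Wang \paper Invisible singularities in complex algebraic geometry \paperinfo arXiv:2608.10973\endref

\ref\key G-K \by T. Gaffney and S. Kleiman \paper Specialization of integral dependence for modules \jour Invent. Math. \vol 137 \yr 1999 \pages 541--574\endref

\ref\key G-M \by T. Gaffney and D. Massey \paper Trends in equisingularity theory \inbook Singularity Theory (Liverpool, 1996) \bookinfo London Math. Soc. Lecture Note Ser. 263 \yr 1999\endref

\ref\key G-T-W \by T. Gaffney, D. Trotman and L. Wilson \paper Equisingularity of sections, $(t^r)$ condition, and the integral closure of modules \paperinfo arXiv preprint, August 2005\endref

\ref\key G-W-P-L \by C. Gibson, K. Wirthm\"uller, A. du Plessis and E. Looijenga \book Topological Stability of Smooth Mappings \bookinfo Lecture Notes in Math. 552 \publ Springer \yr 1976\endref

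\ref\key Go-Ma \by M. Goresky and R. MacPherson \paper Intersection homology II \jour Invent. Math. \vol 72 \yr 1983 \pages 77--129\endref

\ref\key Gr \by A. Grothendieck \book Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2) \publ North-Holland \yr 1968\endref

\ref\key Kl \by S. Kleiman \paper Equisingularity, multiplicity, and dependence \paperinfo arXiv:math/9805062\endref

\ref\key K-R \by M. Koras and P. Russell \paper Contractible threefolds and $\bC^*$-actions on $\bC^3$ \jour J. Algebraic Geom. \vol 6 \yr 1997 \pages 671--695\endref

\ref\key L-R \by L\^e D. T. and C. P. Ramanujam \paper The invariance of Milnor's number implies the invariance of the topological type \jour Amer. J. Math. \vol 98 \yr 1976 \pages 67--78\endref

\ref\key L-S \by L\^e D. T. and K. Saito \paper La constance du nombre de Milnor donne des bonnes stratifications \jour C. R. Acad. Sci. Paris \vol 277 \yr 1973 \pages 793--795\endref

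\ref\key Lo \by E. Looijenga \book Isolated Singular Points on Complete Intersections \bookinfo London Math. Soc. Lecture Note Ser. 77 \publ Cambridge Univ. Press \yr 1984\endref

\ref\key M1 \by D. Massey \paper A little microlocal Morse theory \paperinfo arXiv:math/0006185\endref

\ref\key M2 \by D. Massey \paper Vanishing cycles and Thom's $a_f$ condition \paperinfo arXiv:math/0605369\endref

\ref\key Mi1 \by J. Milnor \book Singular Points of Complex Hypersurfaces \publ Princeton Univ. Press \yr 1968\endref

\ref\key Mi2 \by J. Milnor \book Lectures on the $h$-Cobordism Theorem \publ Princeton Univ. Press \yr 1965\endref

\ref\key W \by J. Wahl \paper Smoothings of normal surface singularities \jour Topology \vol 20 \yr 1981 \pages 219--246\endref

\endRefs
\enddocument
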